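\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Beurling--Ahlfors operator on forms]
{A short proof of the $L^p$ bounds for the Beurling--Ahlfors operator on forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of Hyt\"onen's $L^p$ bounds for the
Beurling--Ahlfors operator on differential forms in $\R^n$. One quadratic
minimization, Plancherel's theorem and H\"older's inequality give the bound
$p^*=\max\{p,p'\}$ in every dimension, and Hyt\"onen's theorem follows at once.
One further inequality between real numbers improves $p^*$ to the sharp constant
$p^*-1$.
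\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda=\bigoplus_{r=0}^n\Lambda^r$ be the exterior algebra of $\R^n$. It has
the orthonormal basis $e_K=e_{k_1}\wedge\dots\wedge e_{k_r}$, where
$K=\{k_1<\dots<k_r\}$. The Beurling--Ahlfors operator of Iwaniec and Martin
\cite{IM} acts on $f=\sum_K f_Ke_K$ by
\begin{equation}\label{eq:S}
 Sf=\sum_K\Big(\sum_{k\in K}R_k^2-\sum_{\ell\notin K}R_\ell^2\Big)f_K\,e_K
   +2\sum_K\sum_{k\in K,\ \ell\notin K}R_kR_\ell f_K\,e_{K-k+\ell}.
\end{equation}
Here $R_kR_\ell$ is the Fourier multiplier with symbol $-\xi_k\xi_\ell/|\xi|^2$, and
$e_{K-k+\ell}$ is $e_K$ with the factor $e_k$ replaced, in its place, by $e_\ell$.
Write $p'=p/(p-1)$ and $p^*=\max\{p,p'\}$. Our aim is a simple proof of the
following theorem.

\begin{theorem}[Hyt\"onen \cite{H}]\label{thm:H}
For $n\ge2$, $0\le r\le n$ and $1<p<\infty$,
\begin{align*}
 \|S\|_{\mathcal L(L^p(\R^n;\Lambda^r))}
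   &\le\Big(\frac{2r(n-r)}{n}+1\Big)(p^*-1)\le(2r+1)(p^*-1),\\
 \|S\|_{\mathcal L(L^p(\R^n;\Lambda))}
   &\le(p^*-1)\times
   \begin{cases} n/2+1,& n\text{ even},\\ n/2+1-1/(2n),& n\text{ odd}.\end{cases}
\end{align*}
\end{theorem}

We deduce it from part (a) of a statement that involves no exterior algebra.
Vectors carry the Euclidean norm and matrices the operator norm.

\begin{theorem}\label{thm:T}
Let $Q(\xi)=\sum_{j,k=1}^nA_{jk}\xi_j\xi_k$, where the $A_{jk}$ are real
$N\times N$ matrices, and suppose that $\|Q(\xi)\|\le|\xi|^2$ for all
$\xi\in\R^n$. Let $T$ be the Fourier multiplier with symbol $Q(\xi)/|\xi|^2$. For
$1<p<\infty$, the norm of $T$ on $L^p(\R^n;\R^N)$ is
\begin{enumerate}
\item[(a)] at most $p^*$;
\item[(b)] in fact at most $p^*-1$.
\end{enumerate}
\end{theorem}

\subsection*{Previous results}
Iwaniec and Martin \cite{IM} showed that the norm of $S$ on $L^p(\R^n;\Lambda)$ is
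at least $p^*-1$, and conjectured equality. Upper bounds $C(n)(p^*-1)$ were
obtained with $C(n)=4n/3+O(1)$ by Ba\~nuelos and Lindeman \cite{BL}, and with
$C(n)=n$ by Petermichl, Slavin and Wick \cite{PSW}. Hyt\"onen's proof of
Theorem~\ref{thm:H} uses It\^o calculus to represent $S$ by a martingale
transform. It then quotes a continuous-time form of Burkholder's sharp inequality
\cite{Bu}, and diagonalizes and optimizes a family of $n2^n\times n2^n$ matrices.

New methods appeared in 2026. Ouyang, Spector and Stockdale \cite{OSS} replaced the
Calder\'on--Zygmund decomposition by an obstacle problem, and obtained a
dimension-free weak $(1,1)$ bound for the Riesz transforms. Agazzi et al.\
\cite{A} proved that the norm of the planar Beurling--Ahlfors operator is $p^*-1$.
They project a scalar potential onto a set of Lipschitz functions to show that an
integrand $L$ of Burkholder and \v Sver\'ak is quasiconvex, and then invoke
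\cite{BM}. They announce an extension to forms for later papers. Ba\~nuelos,
Hormozi and Volberg \cite{BHV} prove weak $(1,1)$ bounds for operators including
those of Theorem~\ref{thm:T}, using a decomposition that goes back to Br\'ezis and
Strauss \cite{BS}. They also report that this decomposition was instrumental in
solving the sharp problem for forms. I therefore claim no priority for the constant
$p^*-1$. I have not seen that solution written out, so the comparisons below are
with the arguments in the papers cited.

\subsection*{What is new}
The contribution is the proof. Unlike \cite{H}, it uses no probability, heat
extension, Bellman function or matrix diagonalization. From \cite{OSS,BHV} it takes
the idea of combining an obstacle decomposition with locality and an $L^2$ bound.
It simplifies the route through \cite{BHV,A,BM} in two places.

\begin{enumerate}
\item \emph{The decomposition is a single minimization.} In
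\cite[Theorem~2.1]{BHV} it is constructed by regularizing two nonlinear equations,
solving them by fixed-point iteration, comparing the solutions and passing to a
limit. We ask for a decomposition only inside a ball, which turns out to be enough.
The candidates for the good part then form a bounded convex set in $L^2$, and we
take the one nearest to $f$ in $H^{-1}$. Its existence and the $H^2$ regularity of
the potential are immediate, and vector values cost nothing.

\item \emph{The $L^p$ bound comes from H\"older's inequality.} The decomposition
gives $\int\min(s,\lambda)^2\le2\int|f|\min(s,\lambda)$, where $s$ is essentially
$|f|+|Tf|$. This is the inequality $\int L\ge0$ of \cite{BM,A} in another form. In
this form it can be treated like Doob's maximal inequality, so Theorem~\ref{thm:H}
does not need Burkholder's majorization.
\end{enumerate}

For scalar measures, the nearest point in energy under a density constraint is the
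classical partial balayage (see \cite{GS}). The test function used below is the one
from Kato's inequality.

Besides Plancherel's theorem and basic integration theory, we use two textbook
facts.
\begin{itemize}
\item A continuous convex function attains its minimum on a nonempty closed bounded
convex subset of a Hilbert space.
\item The chain rule: if $u\in H^1$, and $\Phi$ is $C^1$ with bounded derivative
and $\Phi(0)=0$, then $\Phi(u)\in H^1$ and
$\partial_j\Phi(u)=\Phi'(u)\partial_ju$.
\end{itemize}
The chain rule has a standard consequence:
\begin{equation}\label{eq:local}
 \text{if } u\in H^2(\R^n;\R^N),\text{ then }
 \partial_j\partial_ku=0\text{ a.e.\ on }\{u=0\}.
\end{equation}
Indeed, let $w\in H^1$ be scalar. As $\delta\to0$, the functions
$\delta\arctan(w/\delta)$ tend uniformly to $0$, while their gradients tend in
$L^2$ to $\one_{\{w=0\}}\nabla w$. So $\nabla w=0$ a.e.\ on $\{w=0\}$. Apply this
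to the components of $u$, and then to those of $\partial_ku$.

\section{Proof of Theorem \ref{thm:T}(a)}\label{sec:proof}

The case $p=2$ is Plancherel's theorem, and the adjoint of $T$ satisfies the same
hypothesis as $T$. By duality we may therefore assume $1<p<2$, so that $p^*=p'$.

Fix a ball $B$, a function $f\in L^2(\R^n;\R^N)$ vanishing outside $B$, and
$\eps>0$. The operator $G=(\eps-\Delta)^{-1}$ is bounded, self-adjoint and positive
on $L^2$, and it maps $L^2$ into $H^2$. Put
\[
 T_\eps=-\sum_{j,k}A_{jk}\,\partial_j\partial_k\,G .
\]
Its symbol is $Q(\xi)/(\eps+|\xi|^2)$. Hence $T_\eps$ is a contraction on $L^2$,
and $T_\eps f\to Tf$ in $L^2$ as $\eps\to0$.

\begin{lemma}\label{lem:dec}
For each $\lambda>0$ there are a measurable set $E\subset B$ and a function
$g\in L^2(\R^n;\R^N)$ with $|g|\le\lambda\one_B$ such that
\begin{enumerate}
\item[(i)] $g=f$ and $T_\eps g=T_\eps f$ a.e.\ on $B\setminus E$;
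\item[(ii)] $\lambda|E|\le\int_E|f|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ minimize the continuous convex functional $J(g)=\int(f-g)\cdot G(f-g)$ on
the closed bounded convex set $\{g\in L^2:|g|\le\lambda\one_B\}$. Put
\[
 u=G(f-g)\in H^2,\qquad E=B\cap\{u\ne0\}.
\]
Then $f-g=\eps u-\Delta u$ and
$T_\eps f-T_\eps g=-\sum A_{jk}\partial_j\partial_ku$. So (i) follows from
\eqref{eq:local}.

Let $h=\lambda u/|u|$ on $E$ and $h=g$ elsewhere. Then $|h|\le\lambda\one_B$, so by
minimality
\[
 0\le\frac{d}{dt}\Big|_{t=0}J\big(g+t(h-g)\big)
   =-2\int_E\big(\lambda|u|-u\cdot g\big).
\]
The integrand is nonnegative because $|g|\le\lambda$. It therefore vanishes, which
forces $g=\lambda u/|u|$ a.e.\ on $E$.

For $\delta>0$ let $\Phi(z)=z/\sqrt{|z|^2+\delta}$. This is the gradient of the
convex function $\sqrt{|z|^2+\delta}$, and $\Phi'$ is bounded and positive
semidefinite. Integration by parts gives
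\[
 \int_B(f-g)\cdot\Phi(u)
 =\eps\int_{\R^n}u\cdot\Phi(u)
  +\sum_j\int_{\R^n}\partial_ju\cdot\Phi'(u)\partial_ju\ \ge\ 0 .
\]
Let $\delta\to0$. By dominated convergence,
\[
 0\le\int_E(f-g)\cdot\frac{u}{|u|}\le\int_E(|f|-\lambda),
\]
which is (ii).
\end{proof}

Now put $s=|f|+|T_\eps f|$ and $s_\lambda=\min(s,\lambda)$. The function
\[
 s_\lambda-|f|=\min\big(|T_\eps f|,\ \lambda-|f|\big)
\]
is everywhere at most $\big|\lambda-|f|\big|$ in absolute value. On $B\setminus E$
it lies between $0$ and $|T_\eps g|$, by (i) and $|g|\le\lambda$. Also
\[
 \|T_\eps g\|_2^2\le\|g\|_2^2\le\lambda^2|E|+\int_{B\setminus E}|f|^2 .
\]
Therefore
\begin{align*}
 \int_B(s_\lambda-|f|)^2
 &\le\int_E(\lambda-|f|)^2+\lambda^2|E|+\int_{B\setminus E}|f|^2\\
 &=\int_B|f|^2+2\lambda\Big(\lambda|E|-\int_E|f|\Big)\ \le\ \int_B|f|^2,
\end{align*}
where the last step is (ii). Expanding the square on the left, we obtain
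\begin{equation}\label{eq:trunc}
 \int_Bs_\lambda^2\le2\int_B|f|\,s_\lambda\qquad\text{for all }\lambda>0 .
\end{equation}

Multiply \eqref{eq:trunc} by $\lambda^{p-3}$ and integrate over $\lambda>0$.
Splitting the integrals at $\lambda=s$ gives
\[
 \int_0^\infty s_\lambda^2\,\lambda^{p-3}\,d\lambda=\frac{2s^p}{p(2-p)},\qquad
 \int_0^\infty s_\lambda\,\lambda^{p-3}\,d\lambda=\frac{s^{p-1}}{(p-1)(2-p)} .
\]
So Tonelli's theorem yields
\begin{equation}\label{eq:doob}
 \int_Bs^p\le p'\int_B|f|\,s^{p-1}.
\end{equation}
Since $s\in L^2(B)\subset L^p(B)$, both sides are finite, and H\"older's inequality
gives
\[
 \|T_\eps f\|_{L^p(B)}\le\|s\|_{L^p(B)}\le p'\|f\|_p .
\]
As $\eps\to0$, $T_\eps f\to Tf$ in $L^2$ and hence in $L^p(B)$. Then let $B$
increase to $\R^n$, keeping $f$ fixed. We get $\|Tf\|_p\le p'\|f\|_p$ for all
compactly supported $f\in L^2$, and these are dense in $L^p$. \qed

\section{Proof of Theorem \ref{thm:H}}\label{sec:forms}

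By \eqref{eq:S}, the symbol of $S$ is $Q(\xi)/|\xi|^2$ for a matrix $Q$ of real
quadratic forms. For $|\xi|=1$,
\begin{align*}
 Q(\xi)e_K
 &=\Big(1-2\sum_{k\in K}\xi_k^2\Big)e_K
   -2\sum_{k\in K,\ \ell\notin K}\xi_k\xi_\ell\,e_{K-k+\ell}\\
 &=(e_{k_1}-2\xi_{k_1}\xi)\wedge\dots\wedge(e_{k_r}-2\xi_{k_r}\xi),
\end{align*}
as one sees by expanding the product and using $\xi\wedge\xi=0$. This is the
familiar fact that $Q(\xi)$ is the map induced on $\Lambda$ by the reflection in
$\xi^\perp$. In particular $Q(\xi)$ is orthogonal, and Theorem~\ref{thm:T}(a)
applies. Since $p^*\ge2$, the norm of $S$ on $L^p(\R^n;\Lambda)$, and hence on each
$L^p(\R^n;\Lambda^r)$, is at most
\[
 p^*\le2(p^*-1).
\]

If $1\le r\le n-1$, then $r(n-r)\ge n-1\ge n/2$, so $2r(n-r)/n+1\ge2$. The factors
$n/2+1$ for even $n\ge2$ and $n/2+1-1/(2n)$ for odd $n\ge3$ are also at least $2$.
In the remaining cases $r=0$ and $r=n$ we have $S=\pm I$, of norm $1\le p^*-1$.
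Finally, $2r(n-r)/n\le2r$. \qed

\medskip
Complex-valued forms are covered as well: apply Theorem~\ref{thm:T} to
$Q\oplus Q$, acting on the real and imaginary parts.

\section{The sharp constant: proof of Theorem \ref{thm:T}(b)}

This section is not needed for Theorem~\ref{thm:H}. As before we may assume
$1<p<2$. Put $C=p'-1=1/(p-1)$. In place of H\"older's inequality we use
Burkholder's elementary majorization (see \cite{Bu,BM}):
\begin{equation}\label{eq:maj}
 b^p-C^pa^p\le p^{2-p}\big((a+b)^p-p'a(a+b)^{p-1}\big),\qquad a,b\ge0 .
\end{equation}
Take $a=|f|$ and $b=|T_\eps f|$, and integrate over $B$. By \eqref{eq:doob}, the
right side has nonpositive integral. Thus $\|T_\eps f\|_{L^p(B)}\le C\|f\|_p$, and
we pass to the limit as in Section~\ref{sec:proof}.

It remains to prove \eqref{eq:maj}. By homogeneity assume $a+b=1$. Let
$\varphi(b)=b^p-C^p(1-b)^p$ and $b_0=1/p$. Then $\varphi(b_0)=0$ and
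$\varphi'(b_0)=p^{2-p}p'$, and \eqref{eq:maj} says that
$\varphi(b)\le(b-b_0)\varphi'(b_0)$. Write
\[
 \varphi(b)=(b-b_0)\psi(b),\qquad
 \psi(b)=\int_0^1\varphi'\big(b_0+t(b-b_0)\big)\,dt .
\]
The derivative $\varphi'(b)=pb^{p-1}+pC^p(1-b)^{p-1}$ is concave on $[0,1]$, so
$\psi$ is concave too. Bernoulli's inequality gives
$(1-1/p)^{p-1}\le1-(p-1)/p=1/p$, whence
\[
 \frac{\psi(0)}{\psi(b_0)}=\frac{pC^p}{p^{2-p}p'}=\frac{(p')^{p-1}}{p}\ge1 .
\]
By concavity, $\psi\ge\psi(b_0)$ on $[0,b_0]$ and $\psi\le\psi(b_0)$ on $[b_0,1]$.
In both cases $\varphi(b)\le(b-b_0)\psi(b_0)=(b-b_0)\varphi'(b_0)$. \qed

\medskip
Together with Section~\ref{sec:forms} and the lower bound of \cite{IM}, this gives
$\|S\|_{\mathcal L(L^p(\R^n;\Lambda))}=p^*-1$ for all $n\ge2$ and $1<p<\infty$.

\end{document}
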